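\documentclass[fleqn,centertags]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\H{{\mathrm H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Nm}{N}

\begin{document}
\title{Counting crystallographic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the logarithm of the number of crystallographic groups in dimension $n$ has
order of magnitude $n^2$. The proof resembles in outline the local to global method by which Belolipetsky
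counted maximal arithmetic subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Answering a part of Hilbert's eighteenth problem, Bieberbach~\cite{Bi} proved that in each
dimension $n$ there are only finitely many isomorphism classes of crystallographic groups,
that is, of discrete cocompact groups of isometries of $\R^n$. Their number $s_n$ equals
$2$, $17$, $219$, $4783$ for $n\le4$, and it has been computed for $n=5,6$ in~\cite{PS}.
The growth of $s_n$ is much less understood. Schwarzenberger constructed
$2^{(1+o(1))n^2}$ groups and conjectured that this is the true rate of growth
(see \cite{S}, \cite{H}). The best upper bound known to us in the literature is Buser's
$s_n\le\exp\exp(4n^2)$~\cite{Bu}. In this paper we determine the order of magnitude
of~$\log s_n$.

A crystallographic group is an extension of a finite group, called its point group, by a
lattice of translations. The problem therefore has two halves: one has to count the finite
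subgroups of $\GL_n(\Z)$, and then the extensions belonging to each of them. Let $a_n$ be
the number of conjugacy classes of finite subgroups of $\GL_n(\Z)$. Let $f_n$ be the number
of torsion-free crystallographic groups, which is also the number of compact flat
$n$-manifolds up to diffeomorphism, and let $s_n^{ab}$ be the number of crystallographic
groups with abelian point group. Logarithms are taken to base~$2$.

\begin{theorem}\label{main}
{\bf A.} There is an effectively computable absolute constant $C$ such that for all
large $n$
$$
2^{\,n^2-2n\log n}\le s_n\le 2^{\,Cn^2},\qquad
2^{\,n^2/5}\le a_n\le 2^{\,Cn^2},\qquad
2^{\,n^2/17}\le f_n\le 2^{\,Cn^2}.
$$

\noindent{\bf B.} We have $\log s_n^{ab}=n^2+O\big(n^{3/2}(\log n)^2\big)$.
\end{theorem}

The new statements are the upper bounds. Part~A shows that the exponent $n^2$ predicted by
Schwarzenberger is correct up to a constant factor. We do not prove that the factor is~$1$
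in general. Part~B proves this for abelian point groups, a class which contains his examples.
On the way we obtain a form of the Jordan--Zassenhaus theorem in which the bound does not
depend on the group and has the optimal order (Corollary~\ref{c:JZ}).
\medskip

Our plan resembles that of Belolipetsky~\cite{Be}, who turned the finiteness theorem of Borel
and Prasad~\cite{BP} into a count of maximal arithmetic subgroups. He resolves a subgroup
into a field, a rational form, a collection of local subgroups and a class in a genus. Each
of these is bounded in terms of one quantity, and the local choices are paid for prime by
prime, so that their product stays under control. We resolve a crystallographic group into
a point group, a rational representation, a collection of local lattices, a class in a genus
and an extension class. Our basic estimate is
Proposition~\ref{p:vor}, a bound for $\H^1$ which depends only on the rank. It controls the
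discriminants of endomorphism rings, and class numbers are then bounded through the value
of a zeta function at $2$, as ideals are counted in \cite[3.2]{Be}. The main difficulty is
local. The order of a point group may be divisible by all primes $p\le n+1$, so a bound
$p^{O(n^2/p)}$ at each prime would lose a factor $\log n$ in the exponent.
Propositions~\ref{p:coh} and~\ref{p:loc} provide bounds of the shape $p^{O(n^2/p^2)}$.
The upper bounds are assembled in Section~4, and the lower bounds are given in Section~5.

Several other ideas are borrowed. The passage from finite groups to solvable groups and
then to Sylow subgroups is due to Pyber~\cite{Py}. Comparing lattices over a group and over
its Sylow subgroup by the Krull--Schmidt theorem is classical (see~\cite{J}), and so is
Roquette's description of representations of $p$-groups~\cite{Ro}. Lattices stable under one
operator were counted along a flag by Lipnowski and Tsimerman~\cite{LT}.

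\section{Preliminaries on finite linear groups}

Here we fix the notation and state the results which will be quoted later.

\subsection{}\label{s:not}
All implied constants are absolute, and $\pi(x)$ is the number of primes $p\le x$. We
repeatedly use Chebyshev's bound $\pi(x)\log x=O(x)$ and the convergence of
$\sum_p p^{-2}\log p$.

Let $G$ be a finite group. A {\it $G$-lattice} over $\Z$ (or over $\Z_p$) is a $G$-module $M$
which is free of finite rank over this ring. We say that $M$ lies in the module
$V=M\otimes\Q$, and that $M$ is {\it irreducible} if $V$ is. The number of isomorphism
classes of $G$-lattices in $V$ is denoted by $h(G,V)$. Lattices over $\Z$ are in the same
{\it genus} if their completions $M_p=M\otimes\Z_p$ are isomorphic for all $p$.
Put $T_M=V/M$. Then
$$
\H^2(G,M)=\H^1(G,T_M),\qquad \Ext^1_G(M,M')=\H^1(G,\Hom(M,M')),
$$
and $\H^1(G,M)=T_M^G$ if $M^G=0$.

\subsection{}\label{s:bieb}
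The translations in a crystallographic group $\Gamma$ form a lattice $L$ of rank $n$, which is
the unique maximal abelian normal subgroup. The point group $G=\Gamma/L$ is finite and acts
faithfully on $L$. Conversely, every extension of a finite group by a faithful lattice is
crystallographic. Thus $\Gamma$ is determined by the group $G$, the $G$-lattice $L$ and an
element of $\H^2(G,L)$. For a given $G\subset\GL(L)$, two elements define isomorphic groups
if and only if they are equivalent under the normalizer of $G$ in $\GL(L)$ (see \cite{Ch}).
In particular, $a_n\le s_n$ and $f_n\le s_n$.

\subsection{}\label{s:mink}
Let $G\subset\GL_n(\Z)$ be finite. We recall Minkowski's results (see \cite{Se}).
Reduction modulo $3$ is injective on $G$. The prime divisors of $|G|$ are at most $n+1$.
For each $p$, all finite $p$-subgroups of $\GL_n(\Q)$ are conjugate to subgroups of one
$p$-group $S_p$, and
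\begin{equation}\label{e:Sp}
\log_p|S_p|\le np/(p-1)^2 .
\end{equation}
An element of order $p^k$ requires $\varphi(p^k)\le n$, hence $p^k\le2n$. So the exponent of
$G$ is at most $(2n)^{\pi(n+1)}=2^{O(n)}$.

\subsection{}\label{s:grp}
We need four theorems on finite groups. Let $k(G)$ be the number of conjugacy classes of $G$.
\begin{itemize}
\item[$(a)$] Every finite group is generated by two conjugate solvable subgroups
(Aschbacher--Guralnick \cite{AG}).
\item[$(b)$] The number of groups of order $N$ with prescribed Sylow subgroups is at most
$N^{75\mu+16}$, where $\mu$ is the largest exponent in the prime factorization of $N$
(Pyber \cite{Py}).
\item[$(c)$] A completely reducible solvable subgroup of $\GL_n(\F_q)$ has order at most
$q^{9n/4}$ (P\'alfy \cite{Pa}, Wolf \cite{W}).
\item[$(d)$] A completely reducible subgroup $G$ of $\GL_n(\F_q)$ has $k(G)\le q^{10n}$
(Liebeck--Pyber \cite{LP}).
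\end{itemize}
If $G\subset\GL_n(\Z)$ is finite, then the kernel $N$ of its action on the semisimplification
of $\F_3^n$ is a $3$-group. Its order is at most $3^{3n/4}$ by \eqref{e:Sp}. Since
$k(G)\le|N|\,k(G/N)$, we get
\begin{equation}\label{e:size}
k(G)\le3^{11n},\qquad\text{and}\qquad |G|\le 3^{3n}\ \text{ if $G$ is solvable.}
\end{equation}

\subsection{}\label{s:dev}
Fix a composition series of $V$ with successive quotients $W_1,\dots,W_t$, where $W_1$ is a
submodule. It cuts out on a lattice $M\subset V$ a filtration whose quotients $I_i$ lie in
$W_i$. The long exact sequences give $|\H^j(G,M)|\le\prod_i|\H^j(G,I_i)|$ for $j\ge1$. The
lattice $M$ is an extension of $M/I_1$ by $I_1$, so by induction
\begin{equation}\label{e:dev}
h(G,V)\le\prod_i h(G,W_i)\cdot\max_{I_1,\dots,I_t}\ \prod_{i<j}|\Ext^1_G(I_j,I_i)|.
\end{equation}

Next let $H$ be a finite solvable group, and let $T$ be a torsion $H$-module whose
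$p$-torsion has dimension at most $\sigma_p$ for each $p$. Then
\begin{equation}\label{e:solv}
|\H^1(H,T)|\le\prod_p|H|_p^{\,\sigma_p},
\end{equation}
where $|H|_p$ is the $p$-part of $|H|$. Indeed, take a normal subgroup $N$ of prime index
$p$. The group $\H^1(H/N,T^N)$ is a subquotient of $T$ killed by $p$, so its order is at most
$p^{\sigma_p}$. Now use the inflation--restriction sequence and induction.

\section{Number theoretic results}

\subsection{}\label{p:vor}
We start with an application of the geometry of numbers. It may well be known.

\begin{prop}
For every finite group $G$ and every $G$-lattice $M$ over $\Z$,
$$|\H^1(G,M)|\le 2^{\,\rk M-\rk M^G}.$$
\end{prop}

\begin{proof}
As $\H^1(G,M^G)=0$, the group $\H^1(G,M)$ embeds in $\H^1(G,M/M^G)$. So we may assume that
$M^G=0$. Then $\H^1(G,M)=N/M$, where $N$ is the lattice of those $x\in M\otimes\Q$ for which
$gx-x\in M$ for all $g\in G$.

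Choose a $G$-invariant Euclidean norm, and let $B$ be the open Voronoi cell of $M$ around
$0$. It is convex, symmetric and $G$-stable, its volume is $\covol M$, and no two of its
points are congruent modulo $M$. If $x\in N\cap B$, then $gx$ lies in $B$ and is congruent to
$x$. Hence $gx=x$ for all $g$, and $x=0$. Minkowski's convex body theorem now gives
$\covol M\le2^{\rk M}\covol N$.
\end{proof}

\subsection{}\label{p:class}
Our second result is a bound for class numbers.

\begin{prop}
The genus of an irreducible $G$-lattice $L$ of rank $m$ contains at most $2^{3m^2}$
isomorphism classes.
\end{prop}

\begin{proof}
We may assume that $G$ acts faithfully. Put $V=L\otimes\Q$ and $\Lambda=\End_G(L)$. Then
$D=\End_G(V)$ is a division algebra of dimension $d\le m$ over $\Q$. Let $\Nm$ be the
determinant of its regular representation. Fix a $G$-invariant scalar product on
$V\otimes\R$, and give $D\otimes\R$ the Euclidean norm $\|y\|^2=\tr_V(yy^*)$.

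{\bf 1.} We first bound $X=\covol\Lambda$. The form $\tr_V(xy)$ is unimodular on
$E=\End_\Z(L)$. Let $\theta$ be the operator of averaging over $G$ on $E\otimes\Q$. It is the
orthogonal projection onto $D$, and $\Lambda=E\cap D$, so $\theta E$ is the dual lattice of
$\Lambda$. The exact sequence $0\to E\cap\ker\theta\to E\to\theta E\to0$ embeds
$\theta E/\Lambda$ in $\H^1(G,E\cap\ker\theta)$. The map $y\mapsto y^*$ preserves
$D\otimes\R$ and has determinant $\pm1$ on it. Therefore Proposition~\ref{p:vor} gives
$$X^2=[\theta E:\Lambda]\le2^{m^2}.$$

{\bf 2.} Let $L'\subset V$ be in the genus of $L$. Then $L'_p=x_pL_p$ with
$x_p\in D_p^\times$, and $L'$ is determined by the cosets $x_p\Lambda_p^\times$. Put
$\nu(L')=\prod_p|\Nm x_p|_p^{-1}$. The lattice $J=\Hom_G(L',L)$ has completions
$\Lambda_px_p^{-1}$, so its covolume is $X/\nu(L')$. By Minkowski's theorem it contains an
element $y\ne0$ with $\|y\|\le\sqrt d\,(\covol J)^{1/d}$, and
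$$|\Nm y|=|{\det}_V\,y|^{d/m}\le(\|y\|^2/m)^{d/2}\le\covol J .$$
Thus $yL'$ is a sublattice of $L$ which is isomorphic to $L'$ and has $\nu(yL')\le X$.

{\bf 3.} It follows that the number of classes is at most
$$
X^2\sum_{L'\subset L}\nu(L')^{-2}=X^2\prod_pZ_p,\qquad
Z_p=\sum_{x\in(\Lambda_p\cap D_p^\times)/\Lambda_p^\times}|\Nm x|_p^2,
$$
where $L'$ runs over the genus. Give $\Lambda_p$ additive volume $1$, and let $\delta_p$ be
the volume of $\Lambda_p^\times$. Reduction modulo the radical shows that
$\delta_p\ge(1-1/p)^d$. Hence $Z_p=\delta_p^{-1}\int_{\Lambda_p}|\Nm x|_p\,dx\le2^d$. We use
this for the at most $m$ primes which divide $|G|$. For any other $p$, the ring $\Lambda_p$ is
a product of matrix rings ${\rm M}_k(\cO)$ over unramified extensions $\cO$ of $\Z_p$. A factor
with residue field $\F_q$ contributes $\prod_{j=0}^{k-1}(1-q^{j-2k})^{-1}$ to $Z_p$, so
$Z_p\le(1-p^{-2})^{-d}$. Altogether there are at most
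$2^{m^2}2^{dm}\zeta(2)^d\le2^{3m^2}$ classes.
\end{proof}

\subsection{}\label{p:coh}
In the rest of this section $P$ is a finite $p$-group and lattices are taken over $\Z_p$.
For a lattice $M$ in $V$ we put $w(M)=w(V)=\dim V/(p-1)$.

Let $I$ be an irreducible lattice, and suppose that $z\in P$ acts on $I$ as a central element
of order $p$ of the image of $P$. Such a $z$ exists unless the action is trivial. It has no
non-zero fixed vector, so it makes $I$ a free module of rank $w(I)$ over
$\cO=\Z_p[\zeta_p]$. Consequently
\begin{equation}\label{e:z}
|T_I^{\,z}|=|I/(z-1)I|=p^{w(I)}.
\end{equation}

\begin{prop}
\begin{itemize}
\item[$(i)$] $|\H^1(P,M)|\le p^{w(M)}$ for every lattice $M$.
\item[$(ii)$] $|\Ext^1_P(I,J)|\le p^{w(I)w(J)}$ if $I$ and $J$ are irreducible and non-trivial.
\item[$(iii)$] $|\H^2(P,M)|\le|P|^{w(M)}$ if $M^P=0$.
\end{itemize}
\end{prop}

\begin{proof}
$(i)$ By \ref{s:dev} we may assume that $M$ is irreducible. If the action is trivial, the
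group vanishes. Otherwise it equals $T_M^P\subset T_M^{\,z}$, and we apply \eqref{e:z}.
\medskip

\noindent$(ii)$ Put $M=\Hom(I,J)$. Replacing $P$ by its image in $\GL(I\oplus J)$ does not
change $\H^1(P,M)$. Let $z$ be a central element of order $p$ of this image.

Suppose that $z$ acts non-trivially on both $I$ and $J$. An extension of $I$ by $J$ over
$\langle z\rangle$ is then an $\cO$-module, so it splits. Thus $\H^1(\langle z\rangle,M)=0$
and $\H^1(P,M)=\H^1(P/\langle z\rangle,M^z)$. The lattice $M^z=\Hom_\cO(I,J)$ has
$w(M^z)=w(I)w(J)$, and the bound follows from $(i)$.

Suppose that $z$ acts trivially on $I$, and hence non-trivially on $J$. Then $M^P=0$ and
$$\H^1(P,M)=\Hom_P(I,T_J)=\Hom_P(I,T_J^{\,z}).$$
The module $T_J^{\,z}$ has $w(J)$ composition factors, each of which is the trivial module
$\F_p$. Applying \eqref{e:z} to $I$, with an element chosen for $I$, we see that
$|\Hom_P(I,\F_p)|\le p^{w(I)}$. This gives the bound. The remaining case follows by duality,
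as $\Hom(I,J)=\Hom(J^*,I^*)$.
\medskip

\noindent$(iii)$ By \ref{s:dev} we may assume that $M$ is irreducible. Let $N$ be the kernel
of the action, let $z$ be as in \eqref{e:z}, and put $N_1=\langle N,z\rangle$, $T=T_M$. Two
applications of the inflation--restriction sequence give
$$|\H^1(P,T)|\le|\H^1(P/N_1,T^z)|\cdot|\H^1(N_1/N,T)|\cdot|\Hom(N,T)^{N_1}|.$$
The first factor is at most $|T^z|^{\log_p[P:N_1]}$, because a cocycle is determined by its
values on generators. The second is the order of $\H^2(N_1/N,M)$, a quotient of $M^z=0$. The
abelianization of $N$ has at most $\log_p|N|$ composition factors as an $N_1$-module, and all
of them are trivial. So the third factor is at most $|T^z|^{\log_p|N|}$. It remains to use
\eqref{e:z}.
\end{proof}

\subsection{}\label{p:loc}
We can now count the lattices over a $p$-group.

\begin{prop}
For every $\Q_pP$-module $V$ we have $h(P,V)\le p^{7w(V)^2}$.
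\end{prop}

\begin{proof}
Write $m=\dim V$ and $w=w(V)$. We first show, by induction on $m$ and for all $P$ at once,
that
\begin{equation}\label{e:six}
h(P,V)\le p^{6w^2}\quad\text{if $V$ is irreducible and non-trivial.}
\end{equation}
We may assume that $P$ acts faithfully, so that its center is cyclic.

{\bf 1.} Suppose that $P$ has no normal subgroup isomorphic to $(\Z/p)^2$. Then either $P$ is
cyclic, or $p=2$ and $P$ has a cyclic subgroup of index $2$ containing the central involution
(\cite{Ro}, \cite[Theorem~5.4.10]{Go}). In the first case $V$ is a cyclotomic field, the
lattices are its fractional ideals, and $h(P,V)=1$.

In the second case let $2^k$ be the order of the cyclic subgroup. Then $V$ has dimension at
most $2$ over $\Q_2(\zeta_{2^k})$. Hence $|P|\le4m$, and every lattice is generated by two
elements as a $P$-module. Let $\mathfrak M$ be a maximal order of $\Q_2P$ containing $\Z_2P$.
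We have $|P|\mathfrak M\subset\Z_2P$, and all $\mathfrak M$-lattices in $V$ are isomorphic to
one lattice $L_0$ (see \cite[\S\S18, 41]{Re}). So every class has a representative between
$|P|L_0$ and $L_0$. Choosing its two generators modulo $|P|L_0$, we find
$h(P,V)\le(4m)^{2m}\le2^{6m^2}$.

{\bf 2.} Suppose that $E\cong(\Z/p)^2$ is normal in $P$. It meets the center in a group
$\langle z\rangle$ of order $p$, and $V^z=0$. The other subgroups $E_1,\dots,E_p$ of order $p$
in $E$ are permuted transitively by $P$, and each has as its stabilizer the centralizer $Q$ of
$E$. Therefore
$$V=W_1\oplus\dots\oplus W_p=\Ind_Q^PW_1,\qquad W_i=V^{E_i}.$$
The $W_i$ are non-trivial, irreducible and pairwise non-isomorphic $Q$-modules with
$w(W_i)=w/p$. In particular, $w\ge p$ and $m\le w^2$.

Let $L\subset V$ be a $P$-lattice. Every $Q$-automorphism of $W_1$ extends to a
$P$-automorphism of $V$. So we may assume that $L\cap W_1$ is one of $h(Q,W_1)$ fixed lattices.
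It determines $\tilde I=\bigoplus_i(L\cap W_i)$. The projection onto $W_i$ is
$p^{-1}\sum_{g\in E_i}g$, whence $\tilde I\subset L\subset p^{-1}\tilde I$.

If another $P$-lattice $L'$ with the same $\tilde I$ is isomorphic to $L$ over $Q$, then
$L'=\alpha L$ for a $Q$-automorphism $\alpha$ of $\tilde I$. The lattice $\alpha L$ depends
only on the image of $\alpha$ in $\End_Q(\tilde I)/p\End_Q(\tilde I)$, and this ring has at
most $p^m$ elements. Consequently
$$h(P,V)\le h(Q,W_1)\,h(Q,V)\,p^m.$$
We bound $h(Q,V)$ by \eqref{e:dev} and Proposition~\ref{p:coh}$(ii)$. The induction hypothesis
then gives
$$\log_ph(P,V)\le6(p+1)\frac{w^2}{p^2}+\frac{w^2}2+w^2\le6w^2,$$
since $(p+1)/p^2\le3/4$. This proves \eqref{e:six}.

{\bf 3.} If $V^P=0$, the bound $p^{6w^2}$ follows from \eqref{e:six}, \eqref{e:dev} and
Proposition~\ref{p:coh}$(ii)$. In general a lattice $L$ is an extension of $L'=L/L^P$ by
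$L^P\cong\Z_p^a$, and there are at most $p^{6w^2}$ choices for $L'$. The extension is given by
an $a$-tuple of elements of $B=\Ext^1_P(L',\Z_p)$, and $|B|\le p^w$ by
Proposition~\ref{p:coh}$(i)$. Two $a$-tuples which generate the same subgroup of $B$ are
equivalent under $\GL_a(\Z_p)$, so they give isomorphic lattices. Each subgroup of $B$ has at
most $w$ generators, hence there are at most $p^{w^2}$ subgroups.
\end{proof}

\section{Proof of the theorem. The upper bounds}

\subsection{Counting genera}\label{s:gen}
Let $V$ be an irreducible $\Q G$-module of dimension $m$. We may assume that it is faithful.
If $p\nmid|G|$, then $\Z_pG$ is a maximal order and $V_p=V\otimes\Q_p$ contains a single class
of lattices.

Let $p$ divide $|G|$, let $P$ be a Sylow $p$-subgroup, and fix a $P$-lattice $M$ in $V_p$. As
$[G:P]$ is invertible in $\Z_p$, a $G$-lattice $L\subset V_p$ whose restriction to $P$ is
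isomorphic to $M$ is a direct summand of $\Ind_P^GM$. Write $\Ind_P^GM$ as a sum of
indecomposable lattices $Y_j$. The number of $j$ with $\Hom_G(V_p,Y_j\otimes\Q)\ne0$ is at most
$$\dim\Hom_G(V_p,\Ind_P^GV_p)=\dim\End_P(V_p)\le m^2 .$$
By the Krull--Schmidt theorem, $L$ is isomorphic to a sum of at most $m$ of these $Y_j$.
Together with Proposition~\ref{p:loc} this gives
$$h(G,V_p)\le(m^2+1)^m\,p^{7m^2/(p-1)^2}.$$
So the logarithm of the number of genera in $V$ is at most
$$\pi(m+1)\,m\log(m^2+1)+7m^2\sum_p\frac{\log p}{(p-1)^2}=O(m^2).$$

\subsection{Counting lattices}\label{s:lat}
By \ref{s:gen} and Proposition~\ref{p:class}, an irreducible module of dimension $m$ contains
at most $2^{c_1m^2}$ classes of lattices, where $c_1\ge1$ is an absolute constant. Let now $V$
be any $\Q G$-module of dimension $n$, with composition factors of dimensions $m_i$.
Proposition~\ref{p:vor} gives $|\Ext^1_G(I_j,I_i)|\le2^{m_im_j}$ in \eqref{e:dev}. Hence
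\begin{equation}\label{e:lat}
\log h(G,V)\le c_1\sum_im_i^2+\sum_{i<j}m_im_j\le c_1n^2 .
\end{equation}

Suppose that $G$ is isomorphic to a subgroup of $\GL_n(\Z)$. It has at most $k(G)$ irreducible
rational representations, and therefore at most $(k(G)+1)^n$ rational representations of
dimension $n$. By \eqref{e:size} and \eqref{e:lat},
\begin{equation}\label{e:all}
\#\{\text{classes of $G$-lattices of rank $n$}\}\le2^{c_2n^2}.
\end{equation}

\subsection{Counting point groups}\label{s:pt}
We begin with the solvable subgroups $H\subset\GL_n(\Z)$. A Sylow $p$-subgroup of $H$ is
isomorphic to a subgroup of $S_p$. Each subgroup of $S_p$ has at most $\log_p|S_p|$
generators. By \eqref{e:Sp}, the logarithm of the number of choices for all the Sylow
subgroups together is at most
$$\sum_p(\log_p|S_p|)^2\log p\le n^2\sum_p\frac{p^2\log p}{(p-1)^4}=O(n^2).$$
These choices determine $N=|H|$, and $\log N=O(n)$ by \eqref{e:size}. So $\mu=O(n)$ in
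\ref{s:grp}$(b)$, and there are $2^{O(n^2)}$ possibilities for the abstract group $H$. By
\eqref{e:all}, $\GL_n(\Z)$ has at most $2^{O(n^2)}$ conjugacy classes of finite solvable
subgroups.

Let now $G\subset\GL_n(\Z)$ be any finite subgroup. By \ref{s:grp}$(a)$ it is generated by a
solvable subgroup $H$ and one more element. After a conjugation, $H$ is one of our
representatives. The group $G$ is isomorphic to its image in $\GL_n(\F_3)$, which is generated
by the image of $H$ and one of at most $3^{n^2}$ matrices. So there are at most $2^{c_3n^2}$
possibilities for the abstract group~$G$.

\subsection{Counting extensions}\label{s:ext}
Let $L$ be a faithful $G$-lattice of rank $n$, and let $e$ be the exponent of $G$. For each $p$
choose a Sylow $p$-subgroup $P=P(p)$, and consider the natural map
$$\rho:\H^2(G,L)\longrightarrow\bigoplus_p\H^2(P,L_p/L_p^P).$$
By Proposition~\ref{p:coh}$(iii)$ and \eqref{e:Sp}, the logarithm of the order of the target
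is at most
$$n^2\sum_p\frac{p\log p}{(p-1)^3}=O(n^2).$$

Restriction to $P$ is injective on the $p$-primary part of $\H^2(G,L)$. For an element of
$\ker\rho$ the restriction comes from $\H^2(P,L_p^P)$. This group is a sum of copies of
$\Hom(P,\Q_p/\Z_p)$, so it is killed by $e$. Hence $\ker\rho$ is killed by $e$, and it lies in
the image of $\H^1(G,L/eL)$.

By \ref{s:grp}$(a)$, a cocycle $G\to L/eL$ is determined by its restrictions to two solvable
subgroups. On a solvable subgroup $H$ there are at most $e^n$ coboundaries, and by
\eqref{e:solv} at most $|H|^n$ cohomology classes. Since $\log e=O(n)$ by \ref{s:mink} and
$\log|H|=O(n)$ by \eqref{e:size}, we get $|\ker\rho|\le2^{O(n^2)}$. Therefore
\begin{equation}\label{e:H2}
|\H^2(G,L)|\le2^{c_4n^2}.
\end{equation}

\subsection{The upper bounds in part A}
By \ref{s:bieb}, \ref{s:pt}, \eqref{e:all} and \eqref{e:H2},
$$\max(a_n,f_n)\le s_n\le2^{(c_2+c_3+c_4)n^2}.$$
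All the constants can be computed from the proofs.

\subsection{Abelian case}\label{s:ab}
For part~B the point groups, the lattices and the extensions cannot be bounded separately.
We shall see that a lattice with many extensions is correspondingly rare.

{\bf 1.} {\it Point groups.} If $G$ is abelian, then $V=L\otimes\Q$ is a sum of fields
$\Q(\zeta_{N_i})$, and $G$ acts on the $i$-th summand through a surjection onto the group
$\mu_{N_i}$ of roots of unity. Since $\sum\varphi(N_i)=n$ and $N\le2\varphi(N)^2$, there are
$2^{O(n)}$ possible sequences $(N_i)$. We fix one of them. Then $G$ is a subgroup of
$Z=\prod\mu_{N_i}$. Write $|Z|=\prod p^{z_p}$ and $|G|=\prod p^{r_p}$.

Let $v$ be the number of $i$ with $N_i=1$, and let $u$ be the sum of $\varphi(N_i)$ over those
$N_i$ which have an odd prime divisor. Put $s=v+u/2$ and $z=n-s$. If $2^a$ divides $N$, then
$a\le\varphi(N)$, and $a\le\varphi(N)/2$ when $N$ has an odd prime divisor. The sum of
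$(p-1)a$ over the odd prime powers $p^a$ exactly dividing $N$ is at most $\varphi(N)$. Hence
\begin{equation}\label{e:zp}
z_2\le z,\qquad\sum_{p>2}(p-1)z_p\le u .
\end{equation}
There are $2^{O(n)}$ choices for the numbers $r_p$, and we fix them too. The number of
subgroups of order $p^{r_p}$ in a group of order $p^{z_p}$ is at most the corresponding
Gaussian binomial coefficient, which is less than $4p^{r_p(z_p-r_p)}$. So the number of groups
$G$ is at most
\begin{equation}\label{e:G}
2^{O(n)}\prod_pp^{\,r_p(z_p-r_p)}.
\end{equation}

{\bf 2.} {\it Extensions.} For each $G$ we choose a subgroup $K$ which still surjects onto
every $\mu_{N_i}$, and on which the distinct complex characters occurring in $V$ remain
distinct. This only asks that $K$ be contained in none of $O(n^2)$ proper subgroups of $G$, so
$O(\log n)$ random elements generate such a $K$ with positive probability. By \eqref{e:zp} only
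$O(\sqrt n)$ primes divide $|G|$. The exponent of $G$ is therefore $(2n)^{O(\sqrt n)}$, and
$\log|K|=O(\sqrt n(\log n)^2)$.

For a $G$-lattice $L\subset V$ put $\sigma_p=\dim(L/pL)^K$. This is the dimension of the
$p$-torsion of $T_L^K$. The inflation--restriction sequence and \eqref{e:solv} give
\begin{equation}\label{e:Hab}
|\H^2(G,L)|\le|\H^1(K,T_L)|\cdot|\H^1(G/K,T_L^K)|\le|K|^n\prod_pp^{\,r_p\sigma_p}.
\end{equation}
A $K$-lattice $I$ in $\Q(\zeta_{N_i})$ is a fractional ideal. The space $(I/pI)^K$ has dimension
$1$ if $N_i=p^j$ with $j\ge0$, and it vanishes otherwise. Hence
\begin{equation}\label{e:sig}
\sigma_2\le n-u,\qquad\sigma_p\le s\quad(p>2).
\end{equation}

{\bf 3.} {\it Lattices.} We claim that the number of classes of $G$-lattices in $V$ with
$\sigma_2=\sigma$ is at most
\begin{equation}\label{e:trade}
2^{(n^2-\sigma^2)/2+O(n\log n)}.
\end{equation}
By the choice of $K$ we have $\End_K(V)=\End_G(V)$, so it is enough to count $K$-lattices. Put
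$\tau(L)=\dim\Hom_K(L,\F_2)$. Then $\sigma_2=\tau(L^*)$, and after passing to duals we have to
count the lattices with $\tau(L)=\sigma$.

We build $L$ along a composition series as in \ref{s:dev}. The class number of a field of
discriminant $\Delta$ is at most $100|\Delta|$ (see \cite[3.3]{Be}), and for $\Q(\zeta_N)$ we have
$|\Delta|\le N^{\varphi(N)}$. So there are $2^{O(n\log n)}$ choices for the irreducible pieces.
Consider one step
$$0\to I\to L\to L'\to0,\qquad\rk I=m,\quad\rk L'=n'.$$
By Proposition~\ref{p:vor} there are at most $2^{mn'}$ extension classes. As $\tau(I)\le1$, the
number $\tau(L)$ equals $\tau(L')$ or $\tau(L')+1$.

In the second case the non-zero homomorphism $I\to\F_2$ extends to $L$. Let $I_0$ be its
kernel. The class of the extension then lies in the image of the last map of the exact
sequence
$$\Hom_K(L',I)\to\Hom_K(L',\F_2)\to\Ext^1_K(L',I_0)\to\Ext^1_K(L',I).$$
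Let $b$ be the rank of the first term. The image of the first map has order at most $2^b$, and
by Proposition~\ref{p:vor} the third term has order at most $2^{mn'-b}$. Hence at most
$2^{mn'-\tau(L')}$ extension classes increase $\tau$.

There are at most $2^n$ ways to choose the $\sigma$ steps at which $\tau$ increases, and at these
steps $\tau(L')$ takes the values $0,1,\dots,\sigma-1$. The sum of $mn'$ over all steps is at most
$n^2/2$. This proves \eqref{e:trade}.

{\bf 4.} {\it The total.} We multiply \eqref{e:G}, \eqref{e:Hab} and \eqref{e:trade}, and sum
over the $2^{O(n)}$ values of the parameters which were fixed. It follows that
$\log s_n^{ab}\le\max\Phi+O(n^{3/2}(\log n)^2)$, where
$$
\Phi=\frac{n^2-\sigma^2}2+r_2(z-r_2+\sigma)+\sum_{p>2}r_p(z_p-r_p+s)\log p
$$
and $\sigma\le n-u$. It remains to check that $\Phi\le n^2$.

For odd $p$ we have $r_p\le z_p\le s$, so $r_p(z_p-r_p+s)\le z_ps$. By \eqref{e:zp} the last sum
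is at most $us(\log3)/2\le\frac45us$. Next,
$$r_2(z-r_2+\sigma)-\frac{\sigma^2}2\le\frac{(z+\sigma)^2}4-\frac{\sigma^2}2
=\frac{z^2}2-\frac{(z-\sigma)^2}4 .$$
Finally, $n^2-z^2=s(2n-s)\ge s(3u/2+v)$, because $n\ge u+v$. Thus
$$n^2-\Phi\ge s\Big(\frac v2-\frac u{20}\Big)+\frac{(z-\sigma)^2}4 .$$
The right-hand side is non-negative if $v\ge u/10$. If $v<u/10$, then $s<0.6u$ and
$z-\sigma\ge u/2-v>0.4u$, so it is at least $-0.03u^2+0.04u^2\ge0$. This gives the upper bound
in part~B.

\section{Proof of the theorem. The lower bounds}

These bounds come from standard examples, which we recall for completeness.

\subsection{Crystallographic groups}
Following Schwarzenberger, let $G=\{\pm1\}^n$ act diagonally on $\Z^n$. Let $I$ be a coordinate
line, and let $G_1$ be the factor of $G$ which acts on it by $-1$. Since
$\H^1(G_1,T_I)=\H^2(G_1,I)=0$, we have
$$\H^2(G,I)=\H^1(G/G_1,T_I^{G_1})=\Hom(G/G_1,\Z/2).$$
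Hence $|\H^2(G,\Z^n)|=2^{n(n-1)}$. The normalizer of $G$ in $\GL_n(\Z)$ is the group of signed
permutation matrices. By \ref{s:bieb}, for $n\ge4$,
$$s_n\ge s_n^{ab}\ge\frac{2^{n(n-1)}}{2^n\,n!}\ge2^{\,n^2-2n\log n}.$$

\subsection{Finite groups and flat manifolds}
The group $\{\pm1\}^n$ has at least $2^{\lfloor n^2/4\rfloor}$ subgroups. If two of them are
conjugate in $\GL_n(\Q)$, then comparing characters shows that they differ by a permutation of
the coordinates. So $a_n\ge2^{\lfloor n^2/4\rfloor}/n!$.

Now put $k=\lfloor n/2\rfloor$ and let $G\subset\{\pm1\}^k$. For $g\in G$ let $t(g)\in\R^k$ have
the coordinates $(1-g_i)/4$. The map $t$ is an injective homomorphism modulo $\Z^k$. Hence
$\Z^n$ and the isometries
$$(x,y,y')\mapsto(gx,\ y+t(g),\ y')\quad\text{of}\quad\R^k\times\R^k\times\R^{n-2k}$$
generate a crystallographic group which acts freely and has point group $G$. It determines $G$
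up to a permutation of the $k$ coordinates. So $f_n\ge2^{\lfloor k^2/4\rfloor}/k!$.

This completes the proof of Theorem~\ref{main}.

\section{Corollaries, conjectures, remarks}

\subsection{}\label{c:JZ}
Inequality \eqref{e:lat} is a uniform version of the Jordan--Zassenhaus theorem.

\begin{cor}
There is an absolute constant $c_1$ such that every rational representation of dimension $n$ of
a finite group contains at most $2^{c_1n^2}$ isomorphism classes of lattices. Equivalently,
over any field, an isogeny class of $n$-dimensional algebraic tori contains at most
$2^{c_1n^2}$ isomorphism classes.
\end{cor}

For the second formulation one passes to the character lattices. The order $n^2$ is optimal.
Take $G=\{\pm1\}^n$, and consider the lattices between $2\Z^n$ and $\Z^n$ which contain
$(1,\dots,1)$. There are $2^{n^2/4-O(n)}$ of them, and each projects onto $\Z$ in every
coordinate. An isomorphism between two of them is a diagonal matrix with entries $\pm1$, and such
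a matrix preserves each of these lattices. So they are pairwise non-isomorphic.

\subsection{}
\begin{remark}
The classification of finite simple groups enters only through statements $(a)$, $(b)$ and $(d)$
of \ref{s:grp}. Corollary~\ref{c:JZ} and part~B of the theorem do not depend on it.
\end{remark}

\subsection{}
What remains of Schwarzenberger's conjecture is the value of the constant.

\begin{conj}
$\log s_n=(1+o(1))\,n^2$.
\end{conj}

By part~B this is equivalent to $\log s_n\sim\log s_n^{ab}$. The constant which our proof gives
in part~A is far from $1$, largely because of the use of \ref{s:grp}$(b)$. The analogous problem
for subgroups of the symmetric group was also solved in two stages: Pyber~\cite{Py} found the
order of magnitude $n^2$ of the logarithm of their number, and Roney-Dougal and Tracey~\cite{RT}
later found the constant. Apart from this, the argument of \ref{s:ab} shows that a proof of the
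conjecture will have to estimate lattices and extensions jointly. We do not know the asymptotics
of $\log a_n$ and $\log f_n$ either.

\end{document}
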